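# Computing Shortest Non-Trivial Cycles on Surfaces of Genus $g$ in $\tilde O(n+g^2)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a randomized algorithm that finds a shortest non-contractible and a shortest non-separating cycle on a weighted combinatorial surface of size $n$ and genus $g$, orientable or not, in $\tilde O(n+g^2)$ time. Kutz obtained almost linear time for bounded genus, and the best published bound with polynomial dependence on the genus is $O(g^2n\log n)$. Ours stays almost linear up to genus $\sqrt n$. A smaller exponent of $g$ would give a truly subquadratic algorithm for minimum-weight cycles in sparse graphs.

## 1 Introduction

Many algorithms simplify a surface by cutting it along short cycles, and so depend on the following problem.

**(P)** *Given a weighted undirected graph of size $n$ on a surface of genus $g$, find a shortest non-contractible cycle and a shortest non-separating cycle.*

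Erickson and Har-Peled [7] solved (P) in $O(n^2\log n)$ time. After a subquadratic algorithm for bounded genus by Cabello and Mohar [3], Kutz [15] reached $g^{O(g)}n\log n$ on orientable surfaces. Italiano et al. [13] and Fox [9] reduced this to $2^{O(g)}n\log\log n$. Cabello, Chambers, and Erickson [2] obtained $O(g^2n\log n)$ on all surfaces. These parameterized bounds multiply $n$ by a function of the genus, and at $g=\sqrt n$ none of them is subquadratic.

We show that the dependence can be made additive. Both parts of (P) can be solved with high probability in $\tilde O(n+g^2)$ time, for every genus, orientable or not, and for arbitrary non-negative real weights. Here $\tilde O$ hides a fixed power of $\log n$. This beats all the bounds above by a polynomial factor whenever $n^{\epsilon}\le g\le n^{1-\epsilon}$. For very small genus the earlier algorithms have fewer logarithmic factors.

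Like Kutz, we list homotopy classes and measure each in the universal cover. Our list, however, has only $\tilde O(n+g^2)$ members, and we measure them all together, in polylogarithmic amortized time per class. Section 3 collects the tools we borrow. Section 4 treats non-contractible cycles, and Section 5 builds on it to find non-separating ones.

## 2 Topological Background and Conventions

Let $G$ be a graph cellularly embedded on a closed connected surface $\mathcal M$, with $n$ vertices, edges, and faces in total. By *genus* we mean the Euler genus $g=2-\chi(\mathcal M)$, which is twice the number of handles in the orientable case. The genus of a surface with boundary is that of the surface capped with disks. Logarithms and probability bounds always refer to the size of the original input.

A standard random infinitesimal perturbation makes all weights positive and, with high probability, all shortest paths in $G$ unique. We assume both properties.

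**Cycles.** A *cycle* is a closed walk, and $|W|$ is the length of a walk $W$. Homotopy of cycles is free homotopy. A cycle is *separating* if it is trivial in $\mathbb Z_2$-homology. A simple separating cycle divides the faces into two *sides*, whose genera add up to $g$. We write

$$\ell=\text{length of a shortest non-contractible cycle},\qquad L=\text{length of a shortest non-separating cycle}.$$

We use three classical facts (see [6]). A simple contractible curve bounds a disk. Homotopic simple non-contractible curves are isotopic. If no boundary curve of a connected subsurface is contractible, then its fundamental group injects into that of the surface.

**Thickening.** We picture each vertex as a small disk and each edge as a thin band. Several disjoint curves can then run along the same edge.

## 3 Previous Algorithms

**Shortest loops and small genus.** A shortest non-contractible or non-separating cycle through a given vertex can be found in $O(n\log n)$ time [7]. It therefore suffices to locate one vertex of an optimal cycle. For $g\le2$ we solve (P) by [2]. After linear preprocessing, contractibility of a cycle can be tested in time linear in its number of edges [16].

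**The greedy tree-cotree decomposition** [5, 8, 4]. Let $F$ be a shortest-paths forest grown from a set of *roots*. The *root path* of a vertex $y$ joins it to its root in $F$ and has length $\operatorname{ht}(y)$. For an edge $e=yz$ put
$$\sigma(e)=\operatorname{ht}(y)+|e|+\operatorname{ht}(z).$$
The *cotree* is a maximum spanning tree, with respect to $\sigma$, among the duals of the non-forest edges. All remaining edges are *leftover*. A leftover edge $e$ closes a dual cycle $C_e$ in the cotree, and
$$\sigma(f)\ge\sigma(e)\quad\text{for every edge $f$ crossed by }C_e.\tag{1}$$

With a single root there are $g$ leftover edges. The loops they form with their root paths are a basis of $\mathbb Z_2$-homology, and so are the $C_e$. A dual $\mathbb Z_2$-cycle that avoids $F$ is the sum of the $C_e$ over the leftover edges it crosses.

To break ties in the analysis, give forest, leftover, and cotree edges the *penalties* 0, 1, and 2. A shortest path is *preferred* if it has least penalty among the shortest paths with the same ends. A preferred path meets any root path in a single subpath or not at all.

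**Random clustering** [18]. Given $\rho$, one can partition the vertices in $\tilde O(n)$ time into clusters that, with high probability, have spanning trees of radius at most $\rho$. Each edge $e$ joins different clusters with probability $O(|e|\log n/\rho)$.

**Planar graphs.** We need three results.

- After almost linear preprocessing, the distance between two vertices of the outer face is available in $\tilde O(1)$ time, and a shortest path in $\tilde O(1)$ time per edge [14].
- Given a rooted spanning tree, one can find in linear time two root paths whose removal leaves components with at most two thirds of the vertices [17].
- A Gomory–Hu tree of the dual graph can be computed in almost linear time [1]. Its nodes are the faces. Each tree edge corresponds to a simple cycle that splits the faces as the edge does. The lightest edge between two nodes gives a shortest cycle separating those faces.

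**Monge matrices with small core.** A matrix $A$ is *Monge* if all the numbers
$$A[i,j+1]+A[i+1,j]-A[i,j]-A[i+1,j+1]$$
are non-negative. The non-zero ones, with their positions, form its *core* [19]. Four entries of $A$ determine the sum of the core over a rectangle. So if entries are accessible in $\tilde O(1)$ time, repeated halving finds a core of size $s$ in $\tilde O(1+s)$ time. Conversely, the first column and a range tree on the core give any difference $A[i,j]-A[1,j]$ in $\tilde O(1)$ time.

The next lemma is a variant of the multiplication algorithm of Gawrychowski, Gorbachev, and Kociumaka [10], which extends that of Tiskin [22].

**Lemma 1.** *Let $A$ and $B$ be Monge matrices with the same ordered row set $I$, with $s$ core elements in total, and with entries accessible in $\tilde O(1)$ time. After $\tilde O(|I|+s)$ preprocessing, we can minimize $A[x,j]+B[x,j']$ over $x\in I'$ in $\tilde O(1)$ time, for any columns $j,j'$ and any interval $I'\subseteq I$.*

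*Proof.* It suffices to treat the intervals of a balanced binary subdivision of $I$, which we process bottom-up. For such an interval $I'$, let $f(j,j')$ be the minimum over its second half minus the minimum over its first half.

For $j_1<j_2$, the difference $A[x,j_2]-A[x,j_1]$ is non-increasing in $x$. Hence $f$ is non-increasing in $j$, and likewise in $j'$. The $s'$ core elements between rows of $I'$ divide the columns of each matrix into at most $s'+1$ groups. Columns in one group differ by a constant on $I'$, so $f$ depends only on the groups.

The sign of $f$ is therefore described by a monotone staircase, which we trace with $O(1+s')$ queries to the two halves. A query locates itself relative to the staircase by binary search and descends into one half only. On each level, the numbers $s'$ sum to at most $s$. □

## 4 Our Algorithm for Non-Contractible Cycles

Let $g\ge3$, and assume for now that we know a number $\Lambda$ with $\Lambda\le\ell<2\Lambda$. Two walks with the same ends, both shorter than $\ell/2$, are homotopic. Cutting a walk into single edges and subwalks shorter than $\Lambda/2$ therefore shows:

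$(\ast)$ *Every walk of length $O(\Lambda)$ is homotopic to a concatenation of $O(1)$ edges and preferred paths.*

**Creating a boundary.** We first pass to surfaces with free fundamental group. A *patch* is a connected graph $H$ with a surface $S$, obtained by capping some but not all boundary curves of the thickened $H$. It comes with a weight-preserving map $H\to G$ that induces an injection $\pi_1(S)\to\pi_1(\mathcal M)$. Its *rank* is $k=1-\chi(S)$, and we require $k\ge1$. Statement $(\ast)$ holds in patches too.

We obtain patches from cyclic covers, which Fox [9] used for the directed problem.

**Lemma 2.** *In $\tilde O(n)$ time we can construct random patches of diameter $\tilde O(\Lambda)$, with total size $O(n)$ and $\sum(k-1)=O(g)$. Any fixed non-contractible cycle $\gamma$ of length at most $4\Lambda$ lifts to a cycle in one of them with probability at least $3/4$.*

*Proof.* Take three loops of a tree-cotree decomposition of $G$. Among these loops and their pairwise products there are two orientation-preserving curves that are independent in $\mathbb Z_2$-homology. Counting signed crossings with them defines integer cocycles $\varphi_1,\varphi_2$ on $G$. Their classes are independent modulo 2, hence over $\mathbb Q$.

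The signed crossings of a path with a curve along one common subpath sum to $O(1)$. So $|\varphi_i|=O(1)$ on edges and preferred paths and, by $(\ast)$, on all subwalks of $\gamma$. Thus some non-zero combination $\varphi=a_1\varphi_1+a_2\varphi_2$ with bounded integer coefficients vanishes on $\gamma$. We try all $O(1)$ combinations.

For a large constant $q$, let $G_\varphi$ have the vertices $(v,i)$ with $|i|\le q$. Join $(u,i)$ to $(v,i+\varphi(uv))$ whenever both exist. For the right $\varphi$, the cycle $\gamma$ lifts to a cycle of $G_\varphi$. Reading $i$ modulo $2q+1$ embeds $G_\varphi$ in a finite cover $\mathcal M_\varphi$ of $\mathcal M$.

Cluster $G_\varphi$ with radius $\Theta(\Lambda\log n)$, so that the lift of $\gamma$ stays in one cluster with probability at least $3/4$. Thicken the subgraph $H$ induced by each cluster and cap its contractible boundary curves. If all cycles of $H$ are contractible, the result is a sphere, which we discard. Otherwise no disk contains $H$. The remaining surfaces $S$ are therefore disjoint subsurfaces of $\mathcal M_\varphi$ without contractible boundary curves.

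No such $S$ is a whole component of $\mathcal M_\varphi$, because $\varphi$ vanishes on the cycles of $H$ but remains non-trivial on every finite cover. So these surfaces are patches. Their complement has no disk or other component of positive Euler characteristic, whence $\sum(k-1)\le-\chi(\mathcal M_\varphi)=O(g)$. □

Since $\sum k^2=O(n+g^2)$, we can afford $\tilde O(N+k^2)$ time on a patch of size $N$ and rank $k$. Fix such a patch $(H,S)$.

**Arcs and walls.** Put a new root on each boundary curve of $S$, attached to $H$ across a collar by an edge of weight $\Lambda$. Compute the greedy decomposition for these roots. By Euler's formula it has $k$ leftover edges. Each forms an *arc* with its two root paths.

Draw the arcs as disjoint curves from boundary to boundary in the thickened graph, and give each a direction. Their complement is connected, since $C_e$ crosses only the arc of $e$, and only once. The complement has Euler characteristic 1, so it is a disk.

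Let $\tilde H$ be the lift of $H$ to the universal cover of $S$, with distance function $d$. We call the lifts of the arcs *walls*. They cut the cover into *tiles*, whose adjacency graph is a tree. The next lemma is a version of the tightness of greedy loops [8].

**Lemma 3.** *Every wall runs along a simple path, and each subpath of it is the only preferred path between its ends.*

*Proof.* Consider a wall through a lift of the leftover edge $e$. The lift of $C_e$ through that edge is a line that crosses the wall exactly once, so it separates the wall's ends. Any path between these ends uses an edge $f$ crossed by the line. By (1), it has length at least $\sigma(f)\ge\sigma(e)$, and its penalty is at least 1. The wall attains both bounds.

If another path does so, then $f$ is a lift of $e$ and is its only non-forest edge. That path is a translate of the wall with the same pair of ends. The deck group is torsion-free and acts freely, so the translation is trivial. Uniqueness passes to subpaths. □

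A *region* is an intersection of closed sides of walls. A vertex or edge *belongs* to a region if its disk or band meets it. These intersections are connected, since a wall visits each vertex at most once. By Lemma 3, a preferred path between two vertices of a region belongs to that region and can be drawn inside it.

**Words.** Crossing an arc $c$ one way or the other gives a letter $c$ or $c^{-1}$. Fix a point off the arcs in every vertex disk. The *label* of a walk is the reduced word of its crossings. It lists the walls that separate the ends of the lifted walk. Labels identify $\pi_1(S)$ with the free group on the arcs.

*In the label of a walk of length $O(\Lambda)$, every arc occurs $O(1)$ times.* Indeed, a preferred path of $H$ meets a root path in at most one subpath. Its lift therefore meets at most one lift of that root path, and at most two lifts of any arc. Now apply $(\ast)$.

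We store words in persistent balanced trees with Karp–Rabin fingerprints. Comparisons and longest common prefixes then take $\tilde O(1)$ time. So do the *word operations*: taking a factor (a contiguous subword), inverting, and multiplying with free reduction.

The arc ends at a root, read in order, spell a *root word*. It contains each arc at most twice, and it is reduced because the ends of a wall are distinct. Any passage across a vertex disk spells a factor of a root word or of its inverse. Hence $O(N)$ word operations produce all edge labels.

**Trimming the arcs.** Suppose that $m$ further word operations have been performed, and that every arc occurs $O(1)$ times in each resulting word. We want to measure all the cycles these words describe. The first obstacle is that the arcs overlap, and may have $\Theta(kN)$ edges in total.

Give the arcs random distinct *priorities*, as in a treap [20]. A *record* of a word is a letter whose priority is at least that of every earlier letter. A random permutation has $O(\log n)$ prefix maxima with high probability. We may thus assume that every factor of our words, including the root words, has at most $r=O(\log n)$ records in either reading direction.

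A passage of an arc along an edge is *hidden* if that band contains passages of higher priority on both sides of it. Arcs that meet stay together down to the root. So the passages of $c$ that are not hidden form a subpath $c^\circ$, which contains the leftover edge. Each band has at most $2r$ such passages, so the paths $c^\circ$ have $O(rN)$ vertices in total. We use the same notation for walls.

**Lemma 4.** *Let $b$ and $c$ be distinct walls such that no wall strictly between them has higher priority than $c$. Let $x$ be a vertex of $c$ outside $c^\circ$, let $x^\circ$ be the nearer end of $c^\circ$, and let $v$ be a vertex of $b$. Then either $v$ is on the root path of $x^\circ$, or some shortest path from $x$ to $v$ passes through $x^\circ$.*

*Proof.* On the side of $c$ that contains $b$, some wall $c'$ of higher priority runs along the whole root path of $x^\circ$. It is not strictly between $c$ and $b$, so $v$ belongs to the region between $c$ and $c'$. In this region the root path is a dead end, attached to the rest only at $x^\circ$. A preferred path from $x$ to $v$ stays in the region. □

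**Blocks.** A *block* is a reduced word of at least two letters in which no inner letter has higher priority than either end letter. Let $\mathcal B$ be the set of blocks that are factors of our words or of their inverses.

A block that straddles the junction of a concatenation begins and ends at records, as read from the junction. Each operation therefore adds $O(r^2)$ blocks. We can list $\mathcal B$ without repetitions in $\tilde O(N+m)$ time, using subtree maxima and fingerprints.

A block with at least three letters *splits* at an inner letter of highest priority into two blocks that share this letter. Choose the splits consistently under inversion. Repeated splitting has depth at most $2r$, because the ends of nested blocks are records as read from a common position.

Up to translation, a block $\omega$ determines a first wall $a$ and a last wall $b$. Its inner letters are the walls between them. Define
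$$M_\omega[u,v]=d(u,v)\qquad(u\in a^\circ,\ v\in b^\circ).$$
Suppose that $\omega$ splits at the wall $c$. If $u$ and $v$ both lie on $c$, their distance is measured along $c$. Otherwise
$$d(u,v)=\min_{x\in c^\circ}\bigl(d(x,u)+d(x,v)\bigr).\tag{2}$$
To see this, note that a shortest path from $u$ to $v$ meets $c$. If it does so outside $c^\circ$, apply Lemma 4 to whichever of $u,v$ is not on $c$.

**Families of blocks.** Put two blocks in the same *family* if they have the same first letter, and the same number of records after deleting that letter. There are at most $r$ families per letter. The last letter of a block is such a record, so no member of a family is a proper prefix of another.

Fix the first wall $a$ of a family. Then none of its last walls $b_1,b_2,\dots$ separates another from $a$. The tiles between $a$ and the $b_i$ form a disk $R$ with all these walls on its boundary.

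Place the matrices of the family side by side. Order the rows along $a^\circ$. Order the columns along $\partial R$, starting from the initial end of $a$. This *family matrix* is Monge. Indeed, for rows $u<u'$ and columns $v<v'$, preferred paths from $u$ to $v'$ and from $u'$ to $v$ must meet in $R$, and we can exchange their tails.

The key point is that all these matrices together have a small core, however many blocks there are. The count resembles the bound on parent changes in Klein's algorithm [14].

**Lemma 5.** *For any subset of $\mathcal B$, the family matrices have $O(r^2N)$ rows and $O(r^2N)$ core elements in total.*

*Proof.* The row count follows from trimming. For the cores, fix a tree of preferred paths from every vertex $y$ of $\tilde H$, compatibly with deck transformations. Say that $y$ *distinguishes* an edge $uu'$ not incident with $y$ if its tree paths to $u$ and $u'$ start with different edges.

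Consider a family with wall $a$ and disk $R$, and an edge $uu'$ of $a^\circ$. The function $\Delta(v)=d(u',v)-d(u,v)$ is monotone along the columns. The number of core elements between the rows $u$ and $u'$ is thus one less than its number of values.

Start with $y$ at a column $v$. While $y$ is not on $a$ and does not distinguish $uu'$, move it along the common first edge. This preserves $\Delta(y)$, decreases $d(y,u)$, and keeps $y$ in $R$. On $a$, the function $\Delta$ takes only two values. So all but one of the core elements for $uu'$ can be charged to distinct vertices of $R$ that are not on $a$ and that distinguish $uu'$.

Translate the charges so that each vertex of $H$ receives them at one fixed lift $y$. Suppose that a family with wall $a$ charges $y$. The walls separating the disk of $y$ from $a$, followed by $a$, spell a suffix of an inverted block, and $a$ is a record of this word. Group the walls $a$ by the number of records in this word. There are at most $r$ groups, and within a group no wall separates another from $y$.

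The walls of one group therefore lie on the boundary of a disk of tiles that contains $y$. This disk also contains the tree paths from $y$ to their vertices. Colour these vertices by the first edge of their path. Different colours give disjoint connected subsets of the disk, so no pattern $\alpha\ldots\beta\ldots\alpha\ldots\beta$ appears along its boundary. A sequence over $\deg y$ colours without this pattern changes colour fewer than $2\deg y$ times.

Each distinguished edge is a colour change, and each wall has at most $r$ families on the side of $y$. So $y$ receives at most $2r^2\deg y$ charges. □

**Measuring all words at once.** We can now compute every block matrix in compressed form.

**Lemma 6.** *Suppose that $m$ word operations, starting from edge labels, produce words in which every arc occurs $O(1)$ times. In $\tilde O(N+m)$ time we can find, for each non-empty word, the length of a shortest cycle of $H$ in its homotopy class and a vertex on that cycle. The cycle can then be reported in $\tilde O(k)$ time plus $\tilde O(1)$ time per edge.*

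*Proof.* Reduce each word cyclically, rotate it to begin with a letter of highest priority, and repeat that letter at the end. This gives its *closing block*. It is a factor of the square of the cyclically reduced word. We add these squares to our words before drawing the priorities, so that all closing blocks are in $\mathcal B$.

*Two-letter blocks.* These require distances within one tile. In the graph belonging to a tile, the edges between two adjacent passages in a band form $O(k)$ dead ends, each a copy of a root path. Removing them leaves a plane graph $D$ with at most two copies of each edge of $H$. All its wall vertices are on the outer face. Distances along dead ends are differences of heights, so [14] applied to $D$ gives every entry in $\tilde O(1)$ time.

*Representation.* For each family we store the first column and the core of its matrix. For each block we store one entry $M_\omega[u_1,v_1]$, where $u_1,v_1$ are the initial vertices of $a^\circ,b^\circ$. Then
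$$M_\omega[u,v]=\bigl(M_\omega[u,v]-M_\omega[u_1,v]\bigr)+\bigl(M_\omega[u_1,v]-M_\omega[u_1,v_1]\bigr)+M_\omega[u_1,v_1].$$
The first bracket comes from the family of $\omega$, and the second from that of $\omega^{-1}$. Every entry is thus available in $\tilde O(1)$ time, although the columns are never listed.

To order the blocks of a family along $\partial R$, we compare them in the tile where their words first differ. We also track the parity of orientation reversals along each word, which tells us the orientation of that tile and the direction of the last wall.

*Rounds.* Suppose that the blocks of splitting depth less than $t$ are represented. For each arc $c$, apply Lemma 1 to every pair of families with first letters $c$ and $c^{-1}$. Each family is in at most $r$ pairs, so this takes $\tilde O(N)$ time by Lemma 5.

Equation (2) now gives any entry of a block of depth $t$ in $\tilde O(1)$ time. Its exceptional case is recognized with $O(1)$ word operations, since a vertex of $\tilde H$ is named by a vertex of $H$ and a word. We use this access to extract the representation for all blocks of depth at most $t$. By Lemma 5, this takes $\tilde O(N+m)$ time. There are at most $2r$ rounds.

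*Closing up.* A closing block leads from a wall $a$ to its translate $\tau a$, where $\tau$ is the deck transformation of the word. Every cycle in the class has a $\tau$-invariant lift, and this lift meets $a$. The length we want is therefore $\min_{x\in a}d(x,\tau x)$.

If $x\notin a^\circ$, then $\tau x$ is not on the root path of $x^\circ$, since that path contains only one lift of each vertex. Lemma 4 and the triangle inequality give
$$d(x,\tau x)=d(x,x^\circ)+d(x^\circ,\tau x)\ge d(x^\circ,\tau x^\circ).$$
So we need only the least diagonal entry of the block matrix $M[u,v]=d(u,\tau v)$.

If $M$ has $s$ core elements, they divide its rows into at most $s+1$ intervals within which rows differ by constants. For $u$ and a fixed $u_0$ in one interval,
$$M[u,u]=M[u,u_0]+M[u_0,u]-M[u_0,u_0].$$
As functions of $u$, the first two terms are columns of the closing block and of its inverse. One query of Lemma 1 minimizes their sum over the interval. By Lemma 5, all distinct closing blocks together need $\tilde O(N+m)$ queries.

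To report a cycle, follow the minimizers of (2). This ends in $O(k)$ paths along walls or within tiles. □

**Listing the candidates.** It remains to decide which classes to measure. We approximate short cycles with portals on separator paths, in the manner of Thorup [21]. We then close up pairs of shortest paths, as Horton [12] does for cycle bases.

**Lemma 7.** *There is an $h=O(\log n)$ for which the following holds with $\eta=1/(4h)$. In $\tilde O(N+k^2)$ time we can construct $\tilde O(k)$ walks in $H$, called links, and $\tilde O(k^2)$ candidate cycles, each made of at most $2h+2$ links. For any fixed non-contractible cycle $\gamma$ of $H$ with $|\gamma|\le(1+2\eta)\ell$, with high probability some candidate is homotopic to $\gamma$ and has length at most $|\gamma|+\eta\ell$. The labels of the candidates are produced by $\tilde O(N+k^2)$ word operations that satisfy the hypothesis of Lemma 6.*

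*Proof.* Put $\delta=\eta\Lambda/(2h)$, and let $\Gamma$ be the subgraph covered by the arcs. A vertex of $\Gamma$ is a *terminal* if it is a root, if it has degree at least 3 in $\Gamma$, or if $\lfloor\operatorname{ht}/\delta\rfloor$ differs from the value at its parent. Heights are $\tilde O(\Lambda)$. So there are $\tilde O(k)$ terminals, with $\tilde O(k)$ copies in the tile graph $D$. Every vertex of $\Gamma$ reaches a terminal within distance $\delta$ along its root path, and this route can be followed in $D$ from any copy of the vertex.

*Planar graphs.* Ignore the edges heavier than $\Lambda/4$, and cluster $H$ with radius $\Lambda/4$, independently $O(\log n)$ times. The fundamental cycles of a cluster are shorter than $\ell$. Hence the cluster lifts to $\tilde H$ and is planar. For a suitable $\lambda=\Theta(\Lambda/\log n)$, any fixed walk of length at most $2\lambda$ lies in some cluster with high probability.

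Let $P$ be a cluster or the graph $D$. Walks in $P$ with the same ends are homotopic in $S$. Moreover, $P$ has a spanning forest of depth $\tilde O(\Lambda)$ whose roots can all be joined to a new vertex without losing planarity. For $D$, take the wall vertices as roots.

By [17], two paths of this forest split $P$ in a balanced way. Choose $\tilde O(1)$ *hubs* on them so that each of their vertices is within $\delta$ of a hub. Run Dijkstra's algorithm from every hub, delete the two paths, and recurse on the components. Contracting the deleted paths into the new vertex shows that the hypothesis persists.

The *links* are the computed paths from hubs to terminals that have length at most $4\Lambda$. Each terminal copy has $\tilde O(1)$ of them. A walk between terminals of $P$ stays in one component until it first meets a separator path. It can therefore be replaced by two paths through a hub, at an extra cost of at most $2\delta$.

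*Candidates.* Regard the links as the edges of a graph on the terminals and hubs. Use the Bellman–Ford algorithm to find shortest walks of at most $h$ links between all pairs of link ends. For every pair of directed links, join the end of each to the start of the other by such a walk. Keep the cycles of length at most $4\Lambda$.

We compute labels along the Dijkstra trees, up to distance $4\Lambda$, and then along the candidates. All these words are labels of walks of length $O(\Lambda)$, as Lemma 6 requires.

*Correctness.* The cycle $\gamma$ meets $\Gamma$, because the complement of the arcs is a disk. Start at a vertex of $\Gamma$. Follow $\gamma$ to the last vertex of $\Gamma$ within length $\lambda$, then to the next vertex of $\Gamma$, and repeat until the cycle closes. This gives $O(\log n)$ pieces, each of which has length at most $\lambda$ or is a walk in $D$. Choose $h$ so that there are at most $h/2$ pieces and $2\delta\le\lambda$.

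Extend each piece to terminals and replace it by two links. We obtain a homotopic cycle of at most $h$ links, with length at most $|\gamma|+2h\delta\le|\gamma|+\eta\ell$.

Deleting its longest link leaves a walk of length at most
$$(1+3\eta)(1-4\eta)\ell<\ell.$$
Delete also a link that contains the midpoint of this walk. The two remaining walks are shorter than $\ell/2$. They are thus homotopic to the Bellman–Ford walks with the same ends, which are no longer. So the two deleted links define the required candidate. □

Apply Lemmas 7 and 6 to all patches, and project the results to $G$. Each candidate $W$ with non-empty label yields an *entry*. It consists of $W$ and a homotopic *representative* from Lemma 6, whose length is the *value* of the entry. All entries are non-contractible.

**Lemma 8.** *In $\tilde O(n+g^2)$ time we obtain a list of entries with the following property, with high probability. Every non-trivial homotopy class whose shortest cycles have length $\mu\le(1+2\eta)\ell$ has an entry of value $\mu$ with $|W|\le\mu+\eta\ell$.*

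*Proof.* One run succeeds for a given class with probability at least $1/2$. A run has polynomially many entries, so there are only polynomially many such classes. Hence $O(\log n)$ runs succeed for all of them. □

**Theorem 1.** *A shortest non-contractible cycle on a combinatorial surface of size $n$ and genus $g$ can be found in $\tilde O(n+g^2)$ time, with high probability.*

*Proof.* Find the least weight $t_0$ such that the edges of weight at most $t_0$ contain a non-contractible cycle. This takes a binary search, with the sphere test from Lemma 2 applied to each component. Then $t_0\le\ell\le nt_0$.

Try the $O(\log n)$ values $\Lambda=2^it_0$ in this range, abandoning any run that fails or exceeds the time bound. In each run, take a vertex on a representative of least value and compute a shortest non-contractible cycle through it [7]. Return the best of these cycles. For the right $\Lambda$ it has length $\ell$. □

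## 5 Our Algorithm for Non-Separating Cycles

Lemma 8 already finds $L$ if it is close to $\ell$. Otherwise we raise $\ell$ by cutting along short separating cycles, many at a time.

**Cutting along isometric cycles.** A simple cycle is *isometric* if it contains the shortest path between any two of its vertices. Any other simple cycle has a *chord*: a path that meets it only at its ends and splits it into two shorter simple cycles. In particular, a shortest non-separating cycle is isometric.

Two distinct isometric cycles meet in a path or not at all, as in the planar theory [11, 1]. If one of them is separating, the other therefore lies in the closure of one of its sides.

Suppose we have separating isometric cycles with pairwise disjoint chosen sides, called *outer*. To *cut*, form one *outer piece* from each outer side by capping it with a face. Form also the *centre*, by replacing every outer side in $\mathcal M$ with a single face.

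The genera of the pieces add up to $g$, and their shortest paths remain unique. A cycle of a piece is separating there exactly if it is separating in $\mathcal M$. Hence $L$ is the minimum of its values in the pieces. A non-contractible cycle of a piece is non-contractible in $\mathcal M$, so $\ell$ does not decrease.

We first dispose of very short cycles.

**Lemma 9.** *Suppose that the edges lighter than $t$ contain no non-separating cycle. In $\tilde O(n)$ time we can cut so that all outer pieces have genus at most $g/2$ and the centre has no non-contractible cycle shorter than $t$.*

*Proof.* Each component $X$ of the light subgraph thickens to a sphere with holes, and each of its boundary curves separates $\mathcal M$. Call the components of the remaining surface *zones*. The incidences between zones and components $X$ form a tree, and the genera of the zones add up to $g$.

Replace each $X$ by the Gomory–Hu tree of its planar dual, and join each face of $X$ to the zone behind it. This again gives a tree. Call a Gomory–Hu edge *short* if its weight is less than $t$. The cycle of a short edge is isometric in $G$. Indeed, a chord would lie in $X$, and one of the two shorter cycles would separate the same two faces.

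Contract all edges of the tree that are not short, and choose a centroid with respect to genus. Cut along the cycles of its incident edges. Their outer sides have genus at most $g/2$, and we find them by labelling the faces of $G$.

A simple cycle of the centre that is shorter than $t$ lies in some $X$. It cannot separate two faces of $X$ that were contracted together. So all zones of the centroid lie on one of its sides. The genus of its other side is carried entirely by outer sides, and that side becomes a disk in the centre. □

**Marking the genus.** For longer cycles we need a quick way to tell how an entry divides the genus. Take a greedy decomposition of $G$ with a single root $o$, leftover edges $e_1,\dots,e_g$, and dual cycles $C_1,\dots,C_g$. Fix a face $f_0$ at $o$ and a face $f_i$ at each $e_i$.

A cycle $W$ shorter than $L$ is, modulo 2, the boundary of a unique set $U(W)$ of faces that omits $f_0$. Let $\theta(W)$ be the maximum of $\sigma$ over the edges of $W$, and put
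$$Z(W)=\{\,i:\ f_i\in U(W)\ \text{ and }\ \sigma(e_i)>\theta(W)\,\}.$$
For a simple cycle $Y$, the *marks* of the side $U(Y)$ are the elements of $Z(Y)$. The marks of its other side are the remaining indices in $\{1,\dots,g\}$.

**Lemma 10.**

*(a) Each side of a simple cycle shorter than $L$ has as many marks as its genus. If one such side is contained in another, then so are its marks.*

*(b) If $W$ and $W'$ are homotopic non-contractible cycles, both shorter than $L$ and than $2\ell$, then $Z(W)$ and $Z(W')$ are equal or complementary.*

*Proof.* Let $Y$ be simple and shorter than $L$. Put $U=U(Y)$ and $\theta^*=\theta(Y)+L-|Y|$. We claim:

(3) *The $C_i$ with $i\in Z(Y)$ form a basis of the homology carried by $U$, and they satisfy $\sigma(e_i)\ge\theta^*$.*

Let $B$ consist of $Y$, the tree edges inside $U$, and the other edges $f$ inside $U$ with $\sigma(f)<\theta^*$. We first show that all cycles of $B$ are separating.

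The root path of any vertex of $U$ reaches $Y$. Keep these paths up to their first vertex on $Y$. Any further edge $f$ of $B$ outside $Y$ has $\sigma(f)<\theta^*$. This holds also for a tree edge, which must be the parent edge of some $y\in Y$, so that $\sigma(f)=2\operatorname{ht}(y)\le\theta(Y)$.

Extend $f$ along root paths to vertices $p,q$ of $Y$. The resulting walk has length $\sigma(f)-\operatorname{ht}(p)-\operatorname{ht}(q)$. One of the two parts of $Y$ between $p$ and $q$ contains an edge attaining $\theta(Y)$, so it has length at least $\theta(Y)-\operatorname{ht}(p)-\operatorname{ht}(q)$. Closing the walk with the other part gives a cycle of length at most
$$\sigma(f)+|Y|-\theta(Y)<L.$$
These cycles and $Y$ are separating, and they generate the cycle space of $B$.

Consequently, any dual cycle in $U$ crosses every cycle of $B$ an even number of times. By adding dual cycles around inner vertices of $U$, we can make it avoid $B$. It is then a sum of cycles $C_i$ with $e_i$ inside $U$ and $\sigma(e_i)\ge\theta^*$. All these indices are in $Z(Y)$.

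Conversely, if $i\in Z(Y)$, then $C_i$ does not cross $Y$ by (1), so it lies in $U$. Since the $C_i$ are independent, (3) follows.

Part (a) follows from (3) by taking dimensions and complements, noting that disjoint sets $U$ have disjoint sets $Z$.

For (b), decompose $W$ into simple cycles $Y_j$, ignoring edges traversed back and forth. An edge of $W$ outside $Y_j$ lies on a closed walk of length at most $|W|-|Y_j|$ through a vertex of $Y_j$. Hence
$$\theta(Y_j)\le\theta(W)\le\theta(Y_j)+|W|-|Y_j|.$$
By (3), every $i\in Z(Y_j)$ has $\sigma(e_i)>\theta(W)$. So $Z(W)$ is the symmetric difference of the $Z(Y_j)$.

As $|W|<2\ell$, exactly one $Y_j$ is non-contractible, and it is homotopic to $W$. The others bound disks, so their sets are empty or full. We may therefore assume that $W$ and $W'$ are simple. They are then isotopic, and their sides carry the same two complementary subspaces of homology. Now (3) gives the assertion. □

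**Raising $\ell$.** We can now choose many isometric cycles from the list of Lemma 8 without writing them all out.

**Lemma 11.** *Let $g\ge3$. In $\tilde O(n+g^2)$ time, with high probability, we can do one of the following:*

- *find $L$ and a vertex of a shortest non-separating cycle; or*
- *cut so that all outer pieces have genus at most $g/2$ and all non-contractible cycles of the centre are longer than $(1+\eta)\ell$.*

*Proof.* Compute $\ell$ and the list of Lemma 8. To recognize non-separating entries, give each $C_i$ a random string of $O(\log n)$ bits. Give each edge the XOR of the strings of the $C_i$ that cross it, which takes one pass over the cotree. Then add up along links and candidates.

If a non-separating entry has value at most $(1+2\eta)\ell$, the least such value is $L$, and we are done. Otherwise $L>(1+2\eta)\ell$. Keep the entries with value at most $(1+\eta)\ell$ and $|W|\le(1+2\eta)\ell$. Lemma 10 applies to them and to their representatives.

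*Selection.* Start with $A=\{1,\dots,g\}$, and scan the entries by increasing value. Say that a set *divides* $A$ if it contains some but not all elements of $A$. *Accept* an entry if $Z(W)$ divides $A$. In that case, choose whichever of $Z(W)$ and its complement has at most $g/2$ elements, call these marks *outer*, and remove them from $A$. The set $A$ never becomes empty, and a scanned entry never divides it again.

The representative $Y$ of an accepted entry is shortest in its class. Otherwise an entry of the same class would have been scanned earlier, contradicting acceptance by Lemma 10(b). It follows that $Y$ is simple: a repeated vertex would cut off a subcycle shorter than $\ell$, which is contractible and could be removed.

Suppose that a chord splits $Y$ into $Y_1$ and $Y_2$. Each $Y_j$ is contractible or belongs to a class scanned earlier, so neither $Z(Y_j)$ divides $A$. Of the three sets $U(Y),U(Y_1),U(Y_2)$, one is the disjoint union of the other two, and its genus is the sum of theirs. By Lemma 10(a), $Z(Y)$ is the symmetric difference of $Z(Y_1)$ and $Z(Y_2)$. Then $Z(Y)$ does not divide $A$ either, a contradiction. So $Y$ is isometric.

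*Cutting.* The outer side of an accepted cycle is the one with the outer marks. For two accepted cycles, some side of one is disjoint from some side of the other. These cannot be the two inner sides, which share the marks of the final set $A$. So the outer sides are nested or disjoint, and their marks tell us which.

Cut along the cycles with maximal outer sides. There are at most $g$ of them, and together they use each edge at most twice. Lemma 6 reports them in $\tilde O(n+g^2)$ time.

Suppose that the centre had a simple non-contractible cycle $Y$ of length at most $(1+\eta)\ell$. It is separating, and both of its sides retain positive genus in the centre. By Lemma 10(a), both have marks in the final set $A$. But the class of $Y$ has a scanned entry, which cannot divide $A$. This contradicts Lemma 10(b).

*Implementing the scan.* Give each mark a fresh random string, and hash a set of marks by XOR. We must compare the hash of $Z(W)\cap A$ with zero and with the hash of $A$.

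The *vector* of a walk has as its $i$-th bit the parity of its crossings with the cotree path from $f_0$ to $f_i$. For $W$, this bit tells whether $f_i\in U(W)$. If the marks are ordered by a depth-first search of the cotree, the vector of a single edge is an interval.

By Lemma 2, the patches of rank at least 2 have $\tilde O(g)$ links altogether. We compute their vectors explicitly. The $j$ links in one Dijkstra tree decompose into $O(j)$ edge-disjoint paths, each handled in time proportional to $g$ plus its number of edges. Adding these vectors down the trees takes $\tilde O(n+g^2)$ time in total.

For each such link, store its largest $\sigma$-value. Also keep a search tree, ordered by $\sigma(e_i)$, with the strings of those marks of $A$ whose bit is 1. The hash of $Z(W)\cap A$ is then the XOR of at most $2h+2$ range sums. Removing a mark from $A$ costs $\tilde O(g)$.

A patch of rank 1 and size $N$ has only $\tilde O(1)$ candidates, each with $\tilde O(N)$ edges. We evaluate these edge by edge. One shared two-dimensional range tree on $A$, keyed by depth-first order and by $\sigma(e_i)$, does this in $\tilde O(n)$ time overall. □

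**Theorem 2.** *A shortest non-separating cycle on a combinatorial surface of size $n$ and genus $g$ can be found in $\tilde O(n+g^2)$ time, with high probability.*

*Proof.* By binary search with the homology test above, find the least weight $t$ such that the edges of weight at most $t$ contain a non-separating cycle. Then $t\le L\le nt$. Keep $t$ and $\eta$ fixed, and process pieces recursively.

Discard spheres, and solve pieces of genus 1 or 2 by [2]. For any other piece, compute its $\ell$ by Theorem 1. Discard the piece if $\ell>nt$, apply Lemma 9 if $\ell<t$, and apply Lemma 11 otherwise. After each cut, remove vertices of degree 1 and suppress those of degree 2. The size of a piece is then linear in its number of faces plus its genus.

Along a branch of the recursion, $\ell$ never decreases. Each step halves the genus, raises $\ell$ from below $t$ to at least $t$, or multiplies a value $\ell\in[t,nt]$ by more than $1+\eta$. So the depth is $O(\log^2n)$.

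Each level adds $O(g)$ faces, and its genera sum to at most $g$. It therefore costs $\tilde O(n+g^2)$. The least length found in any piece is $L$, and [7] recovers a cycle from the accompanying vertex. □

**Surfaces with boundary.** Suppose there are $b$ boundary components. For non-contractible cycles, close each with a handle of very heavy edges, as in [7, 15]. The running time becomes $\tilde O(n+(g+b)^2)$. For non-separating cycles, cap the boundaries with disks, which keeps the bound $\tilde O(n+g^2)$.

**The exponent of the genus.** Take any connected weighted graph with $m$ edges that contains a cycle. Thicken it arbitrarily, and glue one sphere with holes to all its boundary curves. Add $O(m)$ very heavy edges to make the embedding cellular. The size and the genus are now $O(m)$.

The complement of the original graph is connected, so each of its simple cycles is non-separating, and hence non-contractible. Either part of (P) therefore finds a minimum-weight cycle of the graph. A bound of $\tilde O(n+g^{2-\epsilon})$, with $0<\epsilon\le1$, would solve that problem in $\tilde O(m^{2-\epsilon})$ time. We know of no such algorithm for sparse graphs.

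## 6 Conclusion

Both kinds of shortest non-trivial cycles can be computed in $\tilde O(n+g^2)$ time on every surface. Lowering the exponent of $g$ requires progress on minimum-weight cycles in general graphs. We have not tried to minimize the logarithmic factors, and we leave a deterministic version open. Directed graphs also remain open, since our convexity and counting arguments use the symmetry of distances.

## References

[1] G. Borradaile, P. Sankowski, C. Wulff-Nilsen. Min $st$-cut oracle for planar graphs with near-linear preprocessing time. *ACM Trans. Algorithms*, 2015. arXiv:1003.1320.

[2] S. Cabello, E. W. Chambers, J. Erickson. Multiple-source shortest paths in embedded graphs. *SIAM J. Comput.*, 2013. arXiv:1202.0314.

[3] S. Cabello, B. Mohar. Finding shortest non-separating and non-contractible cycles for topologically embedded graphs. *Discrete Comput. Geom.*, 2007.

[4] É. Colin de Verdière. Shortest cut graph of a surface with prescribed vertex set. *ESA*, 2010.

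[5] D. Eppstein. Dynamic generators of topologically embedded graphs. *SODA*, 2003.

[6] D. B. A. Epstein. Curves on 2-manifolds and isotopies. *Acta Math.*, 1966.

[7] J. Erickson, S. Har-Peled. Optimally cutting a surface into a disk. *Discrete Comput. Geom.*, 2004.

[8] J. Erickson, K. Whittlesey. Greedy optimal homotopy and homology generators. *SODA*, 2005.

[9] K. Fox. Shortest non-trivial cycles in directed and undirected surface graphs. *SODA*, 2013. arXiv:1111.6990.

[10] P. Gawrychowski, E. Gorbachev, T. Kociumaka. Core-sparse Monge matrix multiplication: improved algorithm and applications. arXiv:2408.04613.

[11] D. Hartvigsen, R. Mardon. The all-pairs min cut problem and the minimum cycle basis problem on planar graphs. *SIAM J. Discrete Math.*, 1994.

[12] J. D. Horton. A polynomial-time algorithm to find the shortest cycle basis of a graph. *SIAM J. Comput.*, 1987.

[13] G. F. Italiano, Y. Nussbaum, P. Sankowski, C. Wulff-Nilsen. Improved algorithms for min cut and max flow in undirected planar graphs. *STOC*, 2011.

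[14] P. N. Klein. Multiple-source shortest paths in planar graphs. *SODA*, 2005.

[15] M. Kutz. Computing shortest non-trivial cycles on orientable surfaces of bounded genus in almost linear time. *SoCG*, 2006. arXiv:cs/0512064.

[16] F. Lazarus, J. Rivaud. On the homotopy test on surfaces. *FOCS*, 2012.

[17] R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.*, 1979.

[18] G. L. Miller, R. Peng, A. Vladu, S. C. Xu. Improved parallel algorithms for spanners and hopsets. *SPAA*, 2015. arXiv:1309.3545.

[19] L. M. S. Russo. Monge properties of sequence alignment. *Theoret. Comput. Sci.*, 2012.

[20] R. Seidel, C. R. Aragon. Randomized search trees. *Algorithmica*, 1996.

[21] M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM*, 2004.

[22] A. Tiskin. Fast distance multiplication of unit-Monge matrices. *Algorithmica*, 2015.
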